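# S-duality for Vafa–Witten invariants of rational surfaces in every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the rank $r$ Vafa–Witten series of $\mathbb P^2$, and of every del Pezzo surface, is a vector-valued mock modular form of depth at most $r-1$, for every $r$. Its completion obeys the predicted S-duality transformation and holomorphic anomaly equation. The theorem extends to every rational surface with a polarization $J$ such that $K\cdot J<0$. The proof identifies a smoothed Harder–Narasimhan wall-crossing formula with the integral of the Kudla–Millson form over a cube, as computed by Funke and Kudla.

## 1. Introduction

### 1.1. The generating series

Let $S$ be a smooth complex projective rational surface with canonical class $K$. Put $\Lambda=H^2(S,\mathbb Z)$, $b=\operatorname{rk}\Lambda$ and $e_S=b+2$. We write
$$e(x)=e^{2\pi ix},\qquad q=e(\tau),\qquad y=e(z),\qquad v=\operatorname{Im}\tau,\qquad \beta=-\operatorname{Im}z/v .$$

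A *charge* is a pair $\gamma=(r,c)\in\mathbb Z_{>0}\times\Lambda$. For a nef class $J$, its slope is $J\cdot c/r$. Let $\mathfrak M_J(\gamma,\delta)$ be the stack of slope semistable torsion-free sheaves of rank $r$ and first Chern class $c$, with $c^2/2r-\mathrm{ch}_2=\delta$. Let $[\,\cdot\,]$ be the virtual Poincaré function, with $[\mathbb A^1]=y^2$, and put
$$H^J_\gamma=\sum_\delta y^{r^2-2r\delta}\,[\mathfrak M_J(\gamma,\delta)]\;q^{\delta-re_S/24}.$$
This depends on $c$ only modulo $r\Lambda$.

A *word* is a sequence $\boldsymbol\gamma=(\gamma_1,\dots,\gamma_n)$ of charges $\gamma_i=(r_i,c_i)$. If its sum is $(r,c)$, its weight is
$$\mathrm{wt}(\boldsymbol\gamma)=q^{\frac12(c^2/r-\sum_i c_i^2/r_i)}\;y^{\sum_{i<j}K\cdot(r_jc_i-r_ic_j)} .$$

Fix an ample class $L$ with $K\cdot L<0$ and put $J=L/\sqrt{L^2}$. Every rational surface has such a class. Let $p(r_1,\dots,r_n)$ be the probability that independent centred Gaussians of variances $1/r_1,\dots,1/r_n$ are in decreasing order. Define $h_\gamma$ recursively by
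$$H^J_\gamma=\sum_{\boldsymbol\gamma}p(r_1,\dots,r_n)\,\mathrm{wt}(\boldsymbol\gamma)\,h_{\gamma_1}\cdots h_{\gamma_n},\tag{1}$$
summing over words with sum $\gamma$ whose letters all have the same slope. Put
$$Z_\gamma(\tau)=\lim_{y\to1}\,(y-y^{-1})\,h_\gamma(\tau,z).$$
The limit exists by Lemma 7. These are the usual series in the two main cases.

* Suppose $S$ is del Pezzo, possibly $\mathbb P^2$, and $L=-K$. The weights in (1) are then symmetric in the letters, so $p$ may be replaced by its average $1/n!$. Thus $h$ is Joyce's logarithm, and by commutativity it is the same for slope and Gieseker stability. It is the refined Vafa–Witten series. The coefficients of $Z$ are the Tanaka–Thomas invariants up to the sign $(-1)^{\dim}$; see [TT] and [Ar, §§4.1, 5.2].
* Suppose $\gcd(r,L\cdot c)=1$. Then $Z_{r,c}$ is the generating series of Euler characteristics of the moduli spaces of stable sheaves.

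### 1.2. Results

For charges $\gamma_1,\gamma_2$ put $r=r_1+r_2$, $\nu=r_1r_2/r$ and $\xi=c_1/r_1-c_2/r_2$. With $K_\perp=K-(K\cdot J)J$, define
$$A_{\gamma_1\gamma_2}(\tau,w)=\sqrt{2\nu}\left(\frac{r\,K\cdot J}{16\pi w^{3/2}}-\frac{r_1r_2\,(J\cdot\xi)(K_\perp\cdot\xi)}{4w^{1/2}}\right)e^{-2\pi\nu w(J\cdot\xi)^2}\,q^{-\nu\xi^2/2}.$$
For $w\ge v$ define, recursively in the rank,
$$\widehat Z_\gamma(\tau;w)=Z_\gamma(\tau)-\int_w^\infty\sum_{\gamma_1+\gamma_2=\gamma}A_{\gamma_1\gamma_2}(\tau,w')\,\widehat Z_{\gamma_1}(\tau;w')\,\widehat Z_{\gamma_2}(\tau;w')\,dw'.\tag{2}$$
The sum is over ordered pairs. Put $\widehat Z_\gamma(\tau)=\widehat Z_\gamma(\tau;v)$.

**Theorem 1.** For every $r\ge1$, the series $Z_{r,c}$ converge on the upper half-plane $\mathbb H$, the expressions (2) converge, and
$$\widehat Z_{r,c}(\tau+1)=e\Big(-\frac{r-1}{2r}c^2-\frac{re_S}{24}\Big)\widehat Z_{r,c}(\tau),\tag{3}$$
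$$\widehat Z_{r,c}(-1/\tau)=(-1)^{r-1}(-i\tau)^{-e_S/2}\,r^{-b/2}\sum_{c'\in\Lambda/r\Lambda}e(-c\cdot c'/r)\,\widehat Z_{r,c'}(\tau),\tag{4}$$
$$\partial_{\bar\tau}\widehat Z_\gamma=\frac i2\sum_{\gamma_1+\gamma_2=\gamma}A_{\gamma_1\gamma_2}(\tau,v)\,\widehat Z_{\gamma_1}\widehat Z_{\gamma_2}.\tag{5}$$
In particular, $(Z_{r,c})_{c}$ is a vector-valued mock modular form of weight $-e_S/2$ and depth at most $r-1$.

Here depth $0$ means weakly holomorphic modular. Depth at most $d$ means that the $\bar\tau$-derivative of the completion is a finite sum of terms $v^{k-2}\bar g\widehat F$, where $g$ is a holomorphic modular form of weight $k$ and $\widehat F$ completes a form of depth at most $d-1$. We do not address whether $r-1$ is minimal.

Put $\widehat Z_{SU(r)}=r^{-1}\widehat Z_{r,0}$ and $\widehat Z_{SU(r)/\mathbb Z_r}=\sum_{c\bmod r}\widehat Z_{r,c}$. Then (4) gives the S-duality formula of Vafa and Witten [VW]:
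$$\widehat Z_{SU(r)}(-1/\tau)=(-1)^{r-1}(r\tau/i)^{-e_S/2}\,\widehat Z_{SU(r)/\mathbb Z_r}(\tau).$$
For $\mathbb P^2$, equation (5) reads
$$\partial_{\bar\tau}\widehat Z_\gamma=-\frac{3i}{32\pi v^{3/2}}\sum_{\gamma_1+\gamma_2=\gamma}\sqrt{2rr_1r_2}\;\bar q^{\,(r_2c_1-r_1c_2)^2/(2rr_1r_2)}\,\widehat Z_{\gamma_1}\widehat Z_{\gamma_2}.$$
For $r=2$ this is the known anomaly of Zagier's class number series, multiplied by $3\eta^{-6}$.

Theorem 1 is deduced from a refined statement. Put $m_r=-\frac16K^2(r^3-r)-2r$.

**Theorem 2.** Each $h_{r,c}$ is the expansion of a meromorphic function on $\mathbb H\times\mathbb C$. Its completion $\widehat h_{r,c}$, defined in §6, is a vector-valued Jacobi form of weight $-b/2$ and index $m_r$. That is, it has the multiplier (3) under $\tau\mapsto\tau+1$, is invariant under $z\mapsto z+1$, is multiplied by $e(-m_r(\tau+2z))$ under $z\mapsto z+\tau$, and satisfies
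$$\widehat h_{r,c}\Big(-\frac1\tau,\frac z\tau\Big)=i(-1)^{r-1}(-ir\tau)^{-b/2}\,e\Big(\frac{m_rz^2}\tau\Big)\sum_{c'\in\Lambda/r\Lambda}e(-c\cdot c'/r)\,\widehat h_{r,c'}(\tau,z).\tag{6}$$

### 1.3. Previous work and what is new

Rank one is Göttsche's formula [G1]. Rank two on $\mathbb P^2$ follows from work of Klyachko, Yoshioka and Zagier [Kl, Y1, Za, VW]. For rank two on other rational surfaces see [G2, M1]; a term like the second one in $A$ appears in [M1]. Manschot treated rank three on $\mathbb P^2$ [M3]. The recent account [Ar, §5.2] records the statement for $\mathbb P^2$ as checked for $r\le3$ and expected in general.

In arbitrary rank the following was available.

* Manschot [M2] expressed the refined series of $\mathbb P^2$ through generalized Appell functions. Chattopadhyaya and Manschot [CM] completed such functions.
* Alexandrov, Manschot and Pioline [AMP] used string dualities to conjecture the completion for $L=-K$. They showed that it leads to a quadratic anomaly equation, as proposed in [MNVW].
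* Taking that conjecture as input, Alexandrov [A1, A2] obtained theta series formulas for $h$ and $\widehat h$ on $\mathbb P^2$, Hirzebruch and del Pezzo surfaces. He proposed an extension to $J$ in the plane spanned by $K$ and a fibre class. Alexandrov and Chattopadhyaya [AC] simplified the anomaly and computed the dependence of these formulas on $J$.

The shape of the refined completion is due to these authors. We prove the conjecture of [AMP] for del Pezzo surfaces, starting from the moduli stacks and assuming no duality. We also carry out the limit $y\to1$ in every rank, although the individual terms have poles of order up to $2r-1$. To my knowledge Theorem 1 is new for $\mathbb P^2$ in each rank $r\ge4$. Both theorems hold for all rational surfaces and all polarizations with $K\cdot J<0$, which goes beyond the range of [A2, AC].

### 1.4. Method

Funke and Kudla [FK] obtain completed indefinite theta series by integrating the Kudla–Millson form over cubes in "good position". We show that any two polarizations $J,J'$ determine such a cube. Its data are the fundamental weights tensored with $J$ and the simple roots tensored with $J'$. Its integral is the Gaussian smoothing of the wall-crossing formula from $J'$ to $J$, so smoothed wall-crossing preserves modularity. We then let $J'$ tend to a fibre class, where the answer is a known Jacobi form.

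## 2. Results used

Put $\vartheta(\tau,z)=q^{1/8}(y^{1/2}-y^{-1/2})\prod_{k\ge1}(1-q^k)(1-q^ky)(1-q^ky^{-1})$.

**(A) The fibre class** [Mo, Theorem 1.1]. On a Hirzebruch surface with fibre class $f$, we have $H^f_{r,c}=0$ unless $r\mid f\cdot c$. In that case
$$H^f_{r,c}=\frac{\eta(\tau)^{2r-3}}{\vartheta(\tau,2rz)\prod_{j=1}^{r-1}\vartheta(\tau,2jz)^2}.$$
Mozgovoy's variables $(q,t)$ are our $(y^2,y^{-2r}q)$. These stacks are not of finite type, and their measures converge in $\mathbb Q((y^{-1}))$.

**(B) Blowing up** ([Y2], [G2], and [Mo, §7] for nef classes). Let $\pi$ be the blow-up of a point, with exceptional curve $E$. For nef $J$,
$$H^{\pi^*J}_{r,\pi^*c+kE}=B_{r,k}\,H^J_{r,c},\qquad B_{r,k}=\eta^{-r}\sum_{\substack{a\in\mathbb Z^r\\ \sum a_i=k}}q^{\frac12(\sum a_i^2-k^2/r)}\,y^{-\sum_{i<j}(a_i-a_j)}.$$

**(C) One wall** [Mo, Proposition 7.1]. Let $J$ be nef with $K\cdot J<0$, and let $J'$ be an infinitesimal ample perturbation of $J$. Then $H^J_\gamma=\sum\mathrm{wt}(\boldsymbol\gamma)\prod_i H^{J'}_{\gamma_i}$. The sum is over words with sum $\gamma$, equal $J$-slopes and strictly decreasing $J'$-slopes.

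**(D) No poles** ([J1, Theorem 8.7], [J2, §6.2]). Define $h^{\mathrm{Jo}}$ by (1) with $1/n!$ in place of $p$. Its coefficients have at most a simple pole at $y=1$. Joyce's theorem applies because $K\cdot J<0$ forces $\mathrm{Ext}^2$ to vanish between semistable sheaves of equal slope, so that $h^{\mathrm{Jo}}$ is the image of his Hall algebra logarithm.

**(E) Theta integrals** [FK, Theorem 4.1 and §2]. Let $V$ be a real quadratic space of signature $(p,d)$, with $pd>0$. Pairs $C_k,C'_k\in V$, $1\le k\le d$, are *in good position* if for each $s\in[0,1]^d$ the vectors $(1-s_k)C_k+s_kC_k'$ span a negative $d$-plane.

For $I\subset\{1,\dots,d\}$, let $\mathcal C_I$ consist of the $C_k$ with $k\in I$ and the $C_k'$ with $k\notin I$. Let $N(I)$ be the Gaussian vector in their span with density proportional to $e^{2\pi(N,N)}$. Put
$$\Phi(x)=2^{-d}\sum_I(-1)^{|I|}\;\mathbb E\prod_{C\in\mathcal C_I}\operatorname{sgn}\,(C,x+N(I)).$$
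The expectations are the generalized error functions of [ABMP, N].

For data in good position, $\Phi(x)e^{-\pi(x,x)}$ is, up to sign, the integral of the Kudla–Millson form [KM] over this compact cube of negative planes. It is therefore a Schwartz function of weight $(p+d)/2$. Explicitly, $\varphi_\tau(x)=\Phi(\sqrt v\,x)\,e(\tau(x,x)/2)$ satisfies
$$\int_V\varphi_{-1/\tau}(x')\,e((x,x'))\,dx'=i^d(-i\tau)^{(p+d)/2}\varphi_\tau(x)\tag{7}$$
for the self-dual measure. The factor $i^d$ arises because the components of the Kudla–Millson form are Hermite functions of degree $d$ in the positive coordinates.

## 3. Kernels

Fix ranks $r_1,\dots,r_n$ with sum $r$. Put
$$\mathfrak a=\Big\{u\in\mathbb R^n:\sum r_iu_i=0\Big\},\qquad\langle u,u'\rangle=\sum r_iu_iu_i' .$$
For $1\le k<n$ let $\alpha_k(u)=u_k-u_{k+1}$ and $\varpi_k(u)=\sum_{i\le k}r_iu_i$. Summation by parts gives
$$\langle u,u'\rangle=\sum_k\varpi_k(u)\,\alpha_k(u').\tag{8}$$
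So, viewed as vectors in $\mathfrak a$, the $\alpha_k$ and $\varpi_k$ are dual bases.

Let $V=\mathfrak a\otimes\Lambda_{\mathbb R}$, with the product form $x\cdot x'$. Intersecting with $J\in\Lambda_{\mathbb R}$ gives a map $V\to\mathfrak a$, written $x\mapsto J\cdot x$. A word determines
$$x=(c_i/r_i-c/r)_i\in V,\qquad \rho=\Big(\sum_{j>i}r_j-\sum_{j<i}r_j\Big)_i\in\mathfrak a,\qquad\kappa=\rho\otimes K .$$
One checks that
$$\mathrm{wt}=e(-\tau x^2/2+z\,\kappa\cdot x),\quad \alpha_k(\rho)=r_k+r_{k+1},\quad \varpi_k(\rho)>0,\quad|\rho|^2=\tfrac13\Big(r^3-\sum r_i^3\Big).$$

A set $I\subset\{1,\dots,n-1\}$ cuts a word into blocks. The block sums form a coarser word $\boldsymbol\gamma_I$. There is an orthogonal decomposition $\mathfrak a=\mathfrak a_I\oplus\mathfrak a^I$, where

* $\mathfrak a_I=\operatorname{span}(\varpi_k:k\in I)$ is the space attached to $\boldsymbol\gamma_I$;
* $\mathfrak a^I=\operatorname{span}(\alpha_k:k\notin I)$ is the orthogonal sum of the spaces attached to the blocks.

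The components of $x$ and $\rho$ are the corresponding vectors of $\boldsymbol\gamma_I$ and of the blocks. Hence $\mathrm{wt}(\boldsymbol\gamma)$ is $\mathrm{wt}(\boldsymbol\gamma_I)$ times the weights of the blocks.

A *kernel* is a function $M$ of words that depends only on the ranks and on $x$, and equals $1$ when $n=1$. Define
$$(M\circ M')(\boldsymbol\gamma)=\sum_IM(\boldsymbol\gamma_I)\prod_{\text{blocks}}M'(\text{block}).$$
This is Écalle's composition of moulds, also used in [AC]. It is associative, since both bracketings give a sum over $I\subset I'$. The identity $\mathrm{id}$ vanishes for $n\ge2$. Inverses exist by induction on $n$, so kernels form a group.

A *family* is a collection $F_{r,c}$ depending on $c$ only modulo $r\Lambda$. Put
$$M[F]_\gamma=\sum_{\boldsymbol\gamma\text{ of sum }\gamma}M(\boldsymbol\gamma)\,\mathrm{wt}(\boldsymbol\gamma)\,F_{\gamma_1}\cdots F_{\gamma_n}.$$
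Call $M$ *summable* if $\sum|M\,\mathrm{wt}|<\infty$ for each $\gamma$. For formal series we require instead that the terms tend to zero. A family has finitely many members in each rank, so for summable kernels
$$M[M'[F]]=(M\circ M')[F].$$

Let $u,u'$ be real linear combinations of $\rho$ and vectors $J\cdot x$, with coefficients independent of the word. Let $N$ be the Gaussian vector in $\mathfrak a$ with density $g(N)=2^{(n-1)/2}e^{-2\pi\langle N,N\rangle}$. Define
$$T_u=\prod_k\mathbf 1(\alpha_k(u)>0),\qquad P_u=\mathbb E\,T_{u+N},$$
$$\Gamma(u,u')=\prod_k\big(\mathbf 1(\alpha_k(u')>0)-\mathbf 1(\varpi_k(u)>0)\big).$$
If $\Gamma(u,u')\neq0$, then (8) gives
$$\langle u,u'\rangle=-\sum_k|\varpi_k(u)|\,|\alpha_k(u')|\le0.\tag{9}$$

The next lemma is a Gaussian version of Langlands' combinatorial lemma; $\Gamma$ is essentially Arthur's function [Art].

**Lemma 1.** We have
$$T_u^{-1}\circ T_{u'}=\Gamma(u,u'),\qquad P_u^{-1}\circ T_{u'}=\mathbb E\,\Gamma(u+N,u'),\qquad P_u^{-1}\circ P_{u'}=\mathbb E\,\Gamma(u+N,u'\pm N).$$
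Either sign may be used in the last formula.

*Proof.* Put $\check T_u=\prod_k(-\mathbf 1(\varpi_k(u)>0))$ and $\check P_u=\mathbb E\,\check T_{u+N}$. Expand
$$\Gamma(u,u')=\sum_I\prod_{k\in I}\big(-\mathbf 1(\varpi_k(u)>0)\big)\prod_{k\notin I}\mathbf 1(\alpha_k(u')>0).$$
The first product depends only on the $\mathfrak a_I$-component of $u$. The second depends only on the block components of $u'$. The corresponding components of $N$ are independent and symmetric. This proves the three formulas with $\check T_u,\check P_u$ in place of the inverses.

For $n\ge2$, (9) gives $\Gamma(u,u)=0$ when $u\ne0$, and $\Gamma(0,0)=0$ directly. Hence $\check T_u=T_u^{-1}$ and $\check P_u=P_u^{-1}$. ∎

For $u=s\,J\cdot x+\theta\rho$, the integral $P_u=\int T_U\,g(U-u)\,dU$ is entire in $\theta$. We may therefore allow complex $\theta$. The next lemma is a form of the derivative formula for generalized error functions in [N, FK].

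**Lemma 2.** Let $s$ and $\theta$ depend smoothly on a parameter $w$. Let $\omega=\partial_wP_u$ on words of length two and $\omega=0$ on other words. Then
$$P_{u(w+\epsilon)}=P_{u(w)}\circ(\mathrm{id}+\epsilon\omega)+O(\epsilon^2).$$

*Proof.* By analytic continuation we may assume $u$ real. Use the $\alpha_k(u)$ as coordinates. The derivative of $P_u$ in the $k$th coordinate is the density of $\alpha_k(u+N)$ at $0$, times the conditional probability of the other inequalities.

The first factor is the derivative of $P$ for the word $(\gamma_k,\gamma_{k+1})$. Conditioning on $\alpha_k(u+N)=0$ replaces $u+N$ by its projection to $\alpha_k^\perp$. So the second factor is $P$ for the word in which $\gamma_k$ and $\gamma_{k+1}$ are merged. Now sum over $k$. ∎

## 4. Wall-crossing from the fibre class

Suppose $S\ne\mathbb P^2$. Then $S$ is an iterated blow-up of a Hirzebruch surface. Let $f$ be the pull-back of the fibre class, so that $f^2=0$ and $K\cdot f=-2$. The family $H^f$ is given by (A) and (B). In §§4–6 we also allow $S=\mathbb F_1$ with $L$ the pull-back of a line.

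For $t\in[0,1]$ put
$$J_0=f/(J\cdot f),\qquad J_t=(1-t)J_0+tJ,\qquad\sigma^2=J_t^2=t(2-t).$$
Then $J\cdot J_t=1$ and $K\cdot J_t<0$, and $J_t$ is ample for $0<t<1$.

For $x\in V$ write $X=J\cdot x$, $Y_t=J_t\cdot x$ and $Y=Y_0$. Let $x_\perp$ be the component of $x$ in the negative definite space $\mathfrak a\otimes\{J,f\}^\perp$, and put $|x_\perp|^2=-x_\perp^2$. Inverting the Gram matrix of $J,J_t$ gives, for $t<1$,
$$-x^2=\frac{\sigma^2|X|^2-2\langle X,Y_t\rangle+|Y_t|^2}{1-\sigma^2}+|x_\perp|^2.\tag{10}$$

We fix $r$, consider only ranks at most $r$, and put $\beta_0=1/(2r^3)$.

**Lemma 3.** The kernel $\Gamma(X,Y)$ is summable over $\mathbb Q((y^{-1}))$ modulo any power of $q$, and analytically for $0<\beta<\beta_0$. The sum $\Gamma(X,Y)[H^f]_\gamma$ extends meromorphically to $\mathbb H\times\mathbb C$, and is meromorphic in $z$ for each $\tau$. After multiplication by a nonzero polynomial in $y$, it is holomorphic for $|\beta|<\beta_0$ and is given there by its formal $q$-expansion.

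*Proof.* Put $a_k=\alpha_k(f\cdot x)\in(r_kr_{k+1})^{-1}\mathbb Z$. Translate $x$ by $(0,\dots,r_{k+1},-r_k,\dots,0)\otimes f$, with nonzero entries in places $k$ and $k+1$.

This preserves the sum of the word, the classes $c_i\bmod r_i\Lambda$, the vector $Y$, and $\varpi_j(X)$ for $j\ne k$. It increases $\varpi_k(X)$ by $r_kr_{k+1}J\cdot f$. It multiplies the weight by
$$\big(q^{-a_k}y^{-2(r_k+r_{k+1})}\big)^{r_kr_{k+1}}.$$
Let $\zeta_k$ be this quantity if $a_k\le0$, and its inverse if $a_k>0$.

The $k$th factor of $\Gamma(X,Y)$ is $-\mathbf 1(\varpi_k(X)>0)$ if $a_k\le0$, and $\mathbf 1(\varpi_k(X)\le0)$ if $a_k>0$. So each orbit of these translations contributes a product of geometric series,
$$\pm\,\mathrm{wt}(\boldsymbol\gamma)\prod_iH^f_{\gamma_i}\prod_k(1-\zeta_k)^{-1},\tag{11}$$
where the initial word $\boldsymbol\gamma$ has $X$ in a fixed bounded set. These geometric series converge formally, and $|\zeta_k|<1$ for $0<\beta<\beta_0$.

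For the initial words, (10) gives $-x^2\ge\frac12|Y|^2+|x_\perp|^2-O(1)$. Their weights are therefore normally summable on $\mathbb H\times\mathbb C$. On a compact set, $|\zeta_k|\ge\frac12$ for only finitely many values of $a_k$. This proves summability and meromorphic continuation.

For $|\beta|<\beta_0$, the only denominators that can vanish are the $1-\zeta_k$ with $a_k=0$ and the factors $y^j-y^{-j}$ in (A). One polynomial in $y$ clears them all. ∎

The next statement is Joyce's wall-crossing formula [J2], started at the boundary of the ample cone as in [M2, CW]. We prove it in the generality needed.

**Proposition 4.** $H^J=\Gamma(X,Y)[H^f]$.

*Proof.* Drop the factors $q^{-re_S/24}$ and work modulo powers of $q$ above a fixed bound $B$. Write $H^t=H^{J_t}$ and $T^t=T_{Y_t}$.

By the Bogomolov inequality only $\delta\ge0$ occurs. Moreover, $H^t$ can change in $0<t<1$ only where $J_t\cdot\lambda=0$ for some $\lambda\in\Lambda$ with $f\cdot\lambda\neq0$ and $-\lambda^2$ bounded in terms of $r,B$ [HL, §4.C]. For such $\lambda$, the numbers $J\cdot\lambda$ and $f\cdot\lambda$ have opposite signs. Formula (10) at $t=0$ then shows that there are finitely many such $\lambda$. So $H^t$ has finitely many jumps, all at rational $t$.

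Denote one-sided limits by $H^{t\pm}$ and $T^{t\pm}$, and put $W^{t\pm}=\mathbf 1(Y_t=0)\,T^{t\pm}$. Grouping letters of equal $J_t$-slope, and using (C), we get
$$T^{t\pm}=T^t\circ W^{t\pm},\qquad H^t=W^{t\pm}[H^{t\pm}].\tag{12}$$
These kernels $W$ are formally summable and supported on $-x^2\ge0$. For $t>0$ this holds because $J_t^\perp$ is negative definite. On the support of $W^{0+}$ we have $-x^2=|x_\perp|^2$, all $\alpha_k(X)>0$, and
$$\kappa\cdot x=(K\cdot J_0)\sum_k\varpi_k(\rho)\alpha_k(X)+\kappa\cdot x_\perp ,$$
which tends to $-\infty$ when $x_\perp$ is bounded.

Now put $\Gamma^t=(T^t)^{-1}\circ T^0=\Gamma(Y_t,Y)$ and $F^t=\Gamma^t[H^0]$. For rational $t>0$ this converges by Lemma 3 applied to $J_t$. On the support of $\Gamma^t$, (9) and (10) give $-x^2\ge|Y|^2/t$.

We claim that the truncated kernel $\Gamma^t$ has finitely many jumps, all rational. Words with $Y=0$ cause no jump in $(0,1]$. If $Y\ne0$ and $-x^2\le2B$, then on the support $Y$ lies in a finite set and $t$ is bounded away from $0$. A jump requires $(1-t)\varpi_k(Y)+t\varpi_k(X)=0$ with $\varpi_k(Y)\ne0$. This leaves finitely many values of $\varpi_k(X)$, and proves the claim.

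By (12), $\Gamma^t=W^{t\pm}\circ\Gamma^{t\pm}$, so $F^t=W^{t\pm}[F^{t\pm}]$. The map $F\mapsto W^{t\pm}[F]$ is injective, by induction on rank. Hence $F^t=H^t$ if and only if $F^{t\pm}=H^{t\pm}$. Since $F^0=H^0$, crossing the finitely many jumps gives $F^1=H^1$. ∎

Thus $H^J$ has the analytic properties stated in Lemma 3.

These properties also hold for $\mathbb P^2$. Indeed, the $B_{r,k}$ have no common zero, because
$$\eta^r\sum_{k\in\mathbb Z}q^{k^2/2r}e(ku)B_{r,k}=\prod_{j=1}^r\sum_{a\in\mathbb Z}q^{a^2/2}e\big(a(u-(r+1-2j)z)\big)$$
is never identically zero in $u$. Near any point we may therefore divide (B) by a suitable $B_{r,k}$.

## 5. Smoothed wall-crossing is a theta integral

Call a family *Jacobi* if it satisfies (6).

The family $H^f$ is Jacobi. On a Hirzebruch surface this follows from (A), the transformation of $\eta$, and
$$\vartheta(-1/\tau,z/\tau)=-i(-i\tau)^{1/2}e(z^2/2\tau)\,\vartheta(\tau,z),$$
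because the function $\mathbf 1(r\mid f\cdot c)$ is its own finite Fourier transform. The theta transformation formula for the root lattice $A_{r-1}$ gives
$$B_{r,k}\Big(-\frac1\tau,\frac z\tau\Big)=(-ir\tau)^{-1/2}e\Big(\frac{(r^3-r)z^2}{6\tau}\Big)\sum_{k'\bmod r}e(kk'/r)\,B_{r,k'}(\tau,z).\tag{13}$$
This is exactly the change in (6) under one blow-up.

Put $\tilde x=\sqrt v\,(x+\beta\kappa)$.

**Proposition 5.** Let $b\ge2$, and let $J^2=J'^2=1$ with $J\cdot J'>0$. The kernel $M=P_{J\cdot\tilde x}^{-1}\circ P_{J'\cdot\tilde x}$ is summable. If $F$ is Jacobi, so is $M[F]$.

*Proof.* Fix $r_1,\dots,r_n$ with $n\ge2$. Give $V$ the form $(x,x')=-x\cdot x'$, which has negative index $d=n-1$. Put
$$C_k=-\varpi_k\otimes J,\qquad C_k'=-\alpha_k\otimes J'.$$

*Good position.* Let $s\in[0,1]^d$, $0\ne\lambda\in\mathbb R^d$ and $C=\sum_k\lambda_k((1-s_k)C_k+s_kC_k')$. Since the two bases are dual,
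$$-(C,C)=\Big|\sum_k\lambda_k(1-s_k)\varpi_k\Big|^2+\Big|\sum_k\lambda_ks_k\alpha_k\Big|^2+2(J\cdot J')\sum_k\lambda_k^2s_k(1-s_k)>0 .$$
So (E) applies.

*The integral.* The span of $\mathcal C_I$ is the orthogonal sum $(\mathfrak a_I\otimes J)\oplus(\mathfrak a^I\otimes J')$. Up to the sign of the form, it is isometric to $\mathfrak a$. The function in (E) is therefore
$$\Phi(x)=\mathbb E\prod_k\tfrac12\big(\operatorname{sgn}\alpha_k(J'\cdot x+N)-\operatorname{sgn}\varpi_k(J\cdot x+N)\big)=\mathbb E\,\Gamma(J\cdot x+N,\,J'\cdot x+N).$$
By Lemma 1, $M=\Phi(\tilde x)$. Write $z=\beta'-\tau\beta$ with $\beta'$ real. Then
$$\varphi_{\tau,z}(x):=M\,\mathrm{wt}=\varphi_\tau(x+\beta\kappa)\,e(\beta'\kappa\cdot x+\tau\beta^2\kappa^2/2).$$
This is a Schwartz function, so $M$ is summable.

Let $\mathcal F$ be the Fourier transform with kernel $e(-x\cdot x')$ and self-dual measure. Passing to $(-1/\tau,z/\tau)$ replaces $(\beta,\beta')$ by $(\beta',-\beta)$. So (7) gives
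$$\mathcal F\varphi_{-1/\tau,\,z/\tau}=i^{n-1}(-i\tau)^{(n-1)b/2}\,e(-\kappa^2z^2/2\tau)\,\varphi_{\tau,z}.\tag{14}$$

*Poisson summation.* Let $\Lambda_{\mathbb R}(r)$ be $\Lambda_{\mathbb R}$ with its form multiplied by $r$. On it consider the tempered distribution $D_r=\sum_{c\in\Lambda}F_{r,c}\,\delta_{c/r}$. By Poisson summation, (6) is equivalent to
$$D_r(-1/\tau,z/\tau)=\varepsilon_r\,\mathcal FD_r(\tau,z),\qquad\varepsilon_r=i(-1)^{r-1}(-i\tau)^{-b/2}e(m_rz^2/\tau).$$

We have an orthogonal decomposition $\bigoplus_i\Lambda_{\mathbb R}(r_i)=V\oplus\Lambda_{\mathbb R}(r)$. The contribution of the ranks $r_1,\dots,r_n$ to $M[F]$ corresponds to the distribution
$$\psi\longmapsto\big\langle D_{r_1}\otimes\dots\otimes D_{r_n},\ \varphi_{\tau,z}\otimes\psi\big\rangle .$$
The Fourier transform respects orthogonal sums. By (14), this distribution obeys the same law as $D_r$, with the constant
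$$\varepsilon_{r_1}\cdots\varepsilon_{r_n}\;i^{n-1}(-i\tau)^{(n-1)b/2}e(-\kappa^2z^2/2\tau).$$
This equals $\varepsilon_r$, because $i^{2n-1}(-1)^{r-n}=i(-1)^{r-1}$ and $\sum_i m_{r_i}-\kappa^2/2=m_r$. ∎

We now move $J'$ to the fibre class, as Zwegers does in negative index one [Zw]. Let $\Phi_t$ be the function $\Phi$ for $J'=J_t/\sigma$. Fix a norm $\|\cdot\|$ on $V$.

**Lemma 6.** Let $\epsilon>0$. There are $C_1,C_2>0$ such that
$$|\Phi_t(x)|\,e^{\pi x^2}\le C_1e^{-C_2\|x\|}$$
whenever $0<\sigma\le\frac12$ and $|\alpha_k(Y)|\ge\epsilon$ for all $k$. For such $x$, we have $\Phi_t(x)\to\mathbb E\,\Gamma(X+N,Y)$ as $t\to0$.

*Proof.* Use the minus sign in Lemma 1 and rescale the second argument of $\Gamma$. This gives
$$\Phi_t(x)=\mathbb E\,\Gamma(U,W),\qquad U=X+N,\quad W=Y_t-\sigma N .$$
The limit follows by dominated convergence.

For the bound, we must integrate $e^{-\pi Q}$, where $Q=-x^2+2|N|^2$, over those $N$ with $\Gamma(U,W)\ne0$. Put $D=W-\sigma U$. Substituting in (10) gives
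$$(1-\sigma^2)(Q-|x_\perp|^2)=|D|^2+2(1+\sigma)\langle D,N\rangle+2(1+\sigma)|N|^2-2(1-\sigma)\langle U,W\rangle .$$
The first three terms come from a binary form of determinant $1-\sigma^2\ge\frac34$, which is uniformly positive definite. By (9), $|D|^2\ge|W|^2+\sigma^2|U|^2$. Hence, with constants independent of $t$,
$$Q\gg|W|^2+\sigma^2|U|^2+|N|^2+|x_\perp|^2+\sum_k|\varpi_k(U)|\,|\alpha_k(W)|.\tag{15}$$

Next, $(1-t)Y=W+(\sigma+t)N-tU$ and $t\le\sigma^2$. So for each $k$,
$$\epsilon\ll|\alpha_k(W)|+\sigma|N|+\sigma^2|U|.$$
Multiply by $|\varpi_k(U)|$ and sum over $k$. By (15) we get $\epsilon|U|\ll Q$.

Finally, $\|x\|\ll|U|+|W|+|N|+|x_\perp|$. Therefore $\|x\|+|N|^2\ll_\epsilon1+Q$, and integration over $N$ gives the bound. ∎

## 6. Proof of Theorem 2

Now $S$ may be $\mathbb P^2$. Put $G=\mathbf 1(X=0)\,P_0$. Since $P_0=p(r_1,\dots,r_n)$, equation (1) says that $H^J=G[h]$. The kernel $G^{-1}$ is bounded and supported on $X=0$, where $-x^2$ is positive definite. So $h=G^{-1}[H^J]$ also has the analytic properties of Lemma 3.

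**The completion.** For $z'\in\mathbb C$ and $w>2v/3$ put
$$u=\sqrt w\,X+\theta\rho,\qquad\theta=\frac{i(z-z')\,K\cdot J}{2\sqrt w},\qquad R=P_u^{-1}\circ T_X,$$
$$\mathbf h(\tau,z,z';w)=R[H^J]=(R\circ G)[h],\qquad\widehat h(\tau,z)=\mathbf h(\tau,z,\bar z;v).\tag{16}$$
For $z'=\bar z$ and $w=v$ we have $u=J\cdot\tilde x$.

By Lemma 1, $R=\int\Gamma(U,X)\,g(U-u)\,dU$. On the support of the integrand, (9) gives $|U-\sqrt wX|^2\ge|U|^2+w|X|^2$. Hence
$$|R|\ll e^{-\frac32\pi w|X|^2},\tag{17}$$
uniformly for bounded $\theta$. Locally in $w$, the same bound holds for $\partial_wR$ with an extra polynomial factor in $|X|$.

The factor $|q^{-x^2/2}|$ grows like $e^{\pi v|X|^2}$ in $X$ and has Gaussian decay in the remaining directions. So $R$ is normally summable, and (16) may be differentiated termwise. The function $\mathbf h$ is meromorphic in $z$ and entire in $z'$.

**Equation (6) for $S\ne\mathbb P^2$.** Suppose $0<\beta<\beta_0$. By Lemma 3 and Proposition 4,
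$$\widehat h=(P_{J\cdot\tilde x}^{-1}\circ T_X\circ T_X^{-1}\circ T_Y)[H^f]=(P^{-1}_{J\cdot\tilde x}\circ T_Y)[H^f].$$
We have $\alpha_k(f\cdot\tilde x)=\sqrt v\,(a_k-2\beta(r_k+r_{k+1}))$. This is bounded away from zero, and is positive exactly when $a_k>0$. Thus $T_Y=T_{J_0\cdot\tilde x}$, and Lemma 6 applies to $\tilde x$. Since $|\mathrm{wt}|=e^{\pi\tilde x^2-\pi v\beta^2\kappa^2}$, dominated convergence gives
$$\widehat h=\lim_{t\to0}\ \Phi_t(\tilde x)[H^f].$$

Each family on the right is Jacobi, by Proposition 5. So (6) holds whenever both $\beta$ and $\beta'$ lie in $(0,\beta_0)$.

Fix $\tau$. Replace $\bar z$ by $z'$ on the right of (6), and $\overline{z/\tau}$ by $z'/\bar\tau$ on the left. Both sides are then meromorphic in $(z,z')\in\mathbb C^2$. They agree on an open subset of the totally real plane $z'=\bar z$, so they agree identically. This proves (6), and also its extension to arbitrary $z'$.

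**Equation (6) for $\mathbb P^2$.** Take $\mathbb F_1$, with $J$ the pull-back of a line. The kernel $R$ does not involve the coefficients $k_i$ of $E$ in the $c_i$. Multiplicativity of the weight gives
$$\sum_{k_1+\dots+k_n=k}\mathrm{wt}\big((r_1,k_1E),\dots,(r_n,k_nE)\big)\prod_iB_{r_i,k_i}=B_{r,k}.$$
With (B), this yields $\mathbf h^{\mathbb F_1}_{r,c+kE}=B_{r,k}\,\mathbf h^{\mathbb P^2}_{r,c}$. The vector $(B_{r,k})_k$ is nonzero and satisfies (13). So (6), for all $z'$, descends to $\mathbb P^2$.

**The other transformations.** The kernel $R$ is unchanged by $\tau\mapsto\tau+1$. Since $c\mapsto c^2/2\bmod\mathbb Z$ is additive, all exponents of $q$ in $\mathbf h_{r,c}$ lie in $-\frac{r-1}{2r}c^2-\frac{re_S}{24}+\mathbb Z$. This gives the multiplier (3).

Invariance of $\widehat h$ under $z\mapsto z+1$ is clear. Applying it at $(-1/\tau,z/\tau)$ and using (6) gives the law for $z\mapsto z+\tau$. ∎

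**Remark.** For $L=-K$, (16) is the completion conjectured in [AMP], in the conventions of [A2]. In this case $G$ may be replaced by $G'=\mathbf 1(X=0)/n!$. Put
$$\mathcal E=\mathbb E\prod_k\big(-\tfrac12\operatorname{sgn}\varpi_k(u+N)\big),\qquad\mathcal E_0=\prod_k\big(-\tfrac12\operatorname{sgn}\varpi_k(X)\big),\qquad C=(-\tfrac12)^{n-1}.$$
In $\mathcal E_0$, read $\operatorname{sgn}(0)^m$ as $1/(m+1)$ for even $m$ and as $0$ for odd $m$. Then $P_u^{-1}=\mathcal E\circ C$. Both $(T_X\circ G')^{-1}$ and $\mathcal E_0\circ C$ equal $(-1)^{n-1}/(m+1)$ if all $\varpi_k(X)\ge0$ and exactly $m$ vanish, and both are zero otherwise. So $\widehat h=(\mathcal E\circ\mathcal E_0^{-1})[h]$. Expanding the inverse gives the sum over Schröder trees in [AMP].

## 7. Proof of Theorem 1

**Lemma 7.** The function $h_\gamma$ has at most a simple pole at $z=0$, and $Z_\gamma$ converges on $\mathbb H$.

*Proof.* Define an associative product of families by
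$$(F*F')_\gamma=\sum\mathrm{wt}(\gamma_1,\gamma_2)\,F_{\gamma_1}F'_{\gamma_2},$$
summing over $\gamma_1+\gamma_2=\gamma$ with equal slopes. The difference $\mathrm{wt}(\gamma_1,\gamma_2)-\mathrm{wt}(\gamma_2,\gamma_1)$ vanishes at $y=1$. So the families whose coefficients have at most a simple pole at $y=1$ form a Lie algebra $\mathfrak g$. By (D), $h^{\mathrm{Jo}}=\log(1+H^J)$ lies in $\mathfrak g$.

Let $h_r$ be the rank $r$ part of $h$, and let $g_r(s)$ be the centred Gaussian density of variance $1/r$. Equation (1) says that $1+H^J$ is the time-ordered exponential of $\sum_rg_r(s)h_r\,ds$. By Magnus' theorem [Ma], $h_r^{\mathrm{Jo}}-h_r$ is a Lie polynomial in $h_1,\dots,h_{r-1}$. By induction, $h_r\in\mathfrak g$.

Finally, a polynomial in $y$ times $h_\gamma$ has a locally uniformly convergent $q$-expansion near $z=0$. The Laurent coefficients at $z=0$ may therefore be taken termwise. ∎

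From now on set $z'=0$, and write $\mathbf h_\gamma(w)=\mathbf h_\gamma(\tau,z,0;w)$.

**The limit $w\to\infty$.** In this limit $\theta\to0$. If some $\alpha_k(X)<0$, then $P_u\to0$. Otherwise $P_u$ tends to the product of the values $P_0$ on the maximal blocks of equal slope. Thus $P_u\to T_X\circ G$, and so $R\to G^{-1}$. By (17),
$$\mathbf h_\gamma(w)\longrightarrow h_\gamma\tag{18}$$
uniformly on a small circle around $z=0$.

**The differential equation.** Lemma 2 gives $R(w+\epsilon)=(\mathrm{id}-\epsilon\omega)\circ R(w)+O(\epsilon^2)$. Hence
$$\partial_w\mathbf h_\gamma=-\sum_{\gamma_1+\gamma_2=\gamma}\omega(\gamma_1,\gamma_2)\,\mathrm{wt}(\gamma_1,\gamma_2)\,\mathbf h_{\gamma_1}\mathbf h_{\gamma_2}.\tag{19}$$
For a word of length two, $|u|^2=\nu\,\alpha_1(u)^2$ for real $u$. Therefore
$$P_u=\sqrt2\int_{-\infty}^{a}e^{-2\pi s^2}ds,\qquad a=\sqrt\nu\Big(\sqrt w\,J\cdot\xi+\frac{izr\,K\cdot J}{2\sqrt w}\Big).$$
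Also $\mathrm{wt}=q^{-\nu\xi^2/2}y^{r_1r_2K\cdot\xi}$. Differentiating in $w$ gives
$$\omega\,\mathrm{wt}=\sqrt{2\nu}\Big(\frac{J\cdot\xi}{2w^{1/2}}-\frac{izr\,K\cdot J}{4w^{3/2}}\Big)\,y^{r_1r_2K_\perp\cdot\xi}\;e^{\pi\nu r^2(K\cdot J)^2z^2/2w}\;e^{-2\pi\nu w(J\cdot\xi)^2}q^{-\nu\xi^2/2}.$$
At $z=0$ this changes sign when $\gamma_1$ and $\gamma_2$ are exchanged. So its constant term cancels exactly in (19). Its linear term is $-4\pi iz\,A_{\gamma_1\gamma_2}(\tau,w)$.

**The pole is simple.** We show by induction on rank that $\mathbf h_\gamma(w)$ has at most a simple pole at $z=0$. By the induction hypothesis and the cancellation just noted, the right side of (19) has at most a simple pole. The coefficients of $z^{-k}$ in $\mathbf h_\gamma(w)$, for $k\ge2$, are therefore independent of $w$. By (18) and Lemma 7 they tend to $0$ as $w\to\infty$. Hence they vanish.

We may thus write
$$\mathbf h_\gamma(w)=\frac{\mathcal Z_\gamma(\tau;w)}{4\pi iz}+O(1).$$
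Since $y-y^{-1}=4\pi iz+O(z^3)$, equations (18) and (19) give
$$\lim_{w\to\infty}\mathcal Z_\gamma=Z_\gamma,\qquad\partial_w\mathcal Z_\gamma=\sum_{\gamma_1+\gamma_2=\gamma}A_{\gamma_1\gamma_2}\,\mathcal Z_{\gamma_1}\mathcal Z_{\gamma_2}.$$
The sum converges absolutely and is $O(w^{-3/2})$. So (2) converges, and $\mathcal Z_\gamma(\tau;w)=\widehat Z_\gamma(\tau;w)$.

**Conclusion.** In §6 we proved the transformations under $\tau\mapsto\tau+1$ and $\tau\mapsto-1/\tau$ for all $z'$. Both preserve the condition $z'=0$. Taking residues at $z=0$ gives (3) and (4); for (4) use $i/\tau=(-i\tau)^{-1}$.

The function $\widehat Z_\gamma(\tau;w)$ is holomorphic in $\tau$ for fixed $w$, and $\partial_{\bar\tau}v=i/2$. This gives (5).

It remains to bound the depth. With $\xi_\perp=\xi-(J\cdot\xi)J$, we have
$$e^{-2\pi\nu v(J\cdot\xi)^2}q^{-\nu\xi^2/2}=\bar q^{\,\nu(J\cdot\xi)^2/2}\,q^{-\nu\xi_\perp^2/2}.$$
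The lattice $\mathbb ZL\oplus(L^\perp\cap\Lambda)$ has finite index in $\Lambda$. So the right side of (5) is a finite sum of terms
$$v^{k-2}\,\bar g\;\Theta\,\widehat Z_{\gamma_1}\widehat Z_{\gamma_2}.$$
Here $g$ is a unary theta series of weight $k\in\{\frac12,\frac32\}$, and $\Theta$ is a holomorphic theta series of a definite lattice with a constant or linear insertion. By the Leibniz rule, depth is subadditive under products. By induction, $\Theta\widehat Z_{\gamma_1}\widehat Z_{\gamma_2}$ has depth at most $(r_1-1)+(r_2-1)=r-2$. Hence $Z_\gamma$ has depth at most $r-1$. ∎

## References

- [A1] S. Alexandrov, *Vafa–Witten invariants from modular anomaly*, arXiv:2005.03680.
- [A2] S. Alexandrov, *Rank N Vafa–Witten invariants, modularity and blow-up*, arXiv:2006.10074.
- [ABMP] S. Alexandrov, S. Banerjee, J. Manschot, B. Pioline, *Indefinite theta series and generalized error functions*, Selecta Math. 24 (2018).
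- [AC] S. Alexandrov, A. Chattopadhyaya, *Remarks on Vafa–Witten theory, or how to sit on a wall*, arXiv:2608.25007.
- [AMP] S. Alexandrov, J. Manschot, B. Pioline, *S-duality and refined BPS indices*, arXiv:1910.03098.
- [Ar] H. Argüz, *Mock modularity of log Gromov–Witten invariants: the mirror to $\mathbb P^2$*, arXiv:2602.08153.
- [Art] J. Arthur, *The trace formula in invariant form*, Ann. of Math. 114 (1981).
- [CM] A. Chattopadhyaya, J. Manschot, *Appell functions for general lattices*, arXiv:2510.10204; *Iterated integrals for generalized Appell functions*, arXiv:2609.26438.
- [CW] I. Coskun, M. Woolf, *The stable cohomology of moduli spaces of sheaves on surfaces*, J. Differential Geom. 121 (2022).
- [FK] J. Funke, S. Kudla, *Theta integrals and generalized error functions, II*, arXiv preprint, August 2017.
- [G1] L. Göttsche, *The Betti numbers of the Hilbert scheme of points on a smooth projective surface*, Math. Ann. 286 (1990).
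- [G2] L. Göttsche, *Theta functions and Hodge numbers of moduli spaces of sheaves on rational surfaces*, Comm. Math. Phys. 206 (1999).
- [HL] D. Huybrechts, M. Lehn, *The geometry of moduli spaces of sheaves*, 2nd ed., Cambridge, 2010.
- [J1] D. Joyce, *Configurations in abelian categories III*, Adv. Math. 215 (2007).
- [J2] D. Joyce, *Configurations in abelian categories IV*, Adv. Math. 217 (2008).
- [Kl] A. Klyachko, *Moduli of vector bundles and numbers of classes*, Funct. Anal. Appl. 25 (1991).
- [KM] S. Kudla, J. Millson, *The theta correspondence and harmonic forms I*, Math. Ann. 274 (1986).
- [M1] J. Manschot, *BPS invariants of N=4 gauge theory on a surface*, arXiv:1103.0012.
- [M2] J. Manschot, *Sheaves on $\mathbb P^2$ and generalized Appell functions*, arXiv:1407.7785.
- [M3] J. Manschot, *Vafa–Witten theory and iterated integrals of modular forms*, arXiv:1709.10098.
- [Ma] W. Magnus, *On the exponential solution of differential equations for a linear operator*, Comm. Pure Appl. Math. 7 (1954).
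- [MNVW] J. Minahan, D. Nemeschansky, C. Vafa, N. Warner, *E-strings and N=4 topological Yang–Mills theories*, Nucl. Phys. B 527 (1998).
- [Mo] S. Mozgovoy, *Invariants of moduli spaces of stable sheaves on ruled surfaces*, arXiv:1302.4134.
- [N] C. Nazaroglu, *r-tuple error functions and indefinite theta series of higher depth*, Commun. Number Theory Phys. 12 (2018).
- [TT] Y. Tanaka, R. Thomas, *Vafa–Witten invariants for projective surfaces II: semistable case*, arXiv:1702.08488.
- [VW] C. Vafa, E. Witten, *A strong coupling test of S-duality*, Nucl. Phys. B 431 (1994).
- [Y1] K. Yoshioka, *The Betti numbers of the moduli space of stable sheaves of rank 2 on $\mathbb P^2$*, J. Reine Angew. Math. 453 (1994).
- [Y2] K. Yoshioka, *Chamber structure of polarizations and the moduli of stable sheaves on a ruled surface*, Internat. J. Math. 7 (1996).
- [Za] D. Zagier, *Nombres de classes et formes modulaires de poids 3/2*, C. R. Acad. Sci. Paris 281 (1975).
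- [Zw] S. Zwegers, *Mock theta functions*, thesis, Utrecht, 2002.
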